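# On inverse systems of free modules and gaps in the categoricity spectrum of complete $L_{\omega_1\omega}$-sentences

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a sentence $\psi$ of $L_{\omega_1\omega}$, let $I(\lambda,\psi)$ be the number of isomorphism types of its models of cardinality $\lambda$. Shelah proved, assuming $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$, that categoricity in all the uncountable $\aleph_n$ implies categoricity in every uncountable cardinal. Later Hart and Shelah showed that categoricity can stop below $\aleph_\omega$. In their examples it never returns. We prove in ZFC that it can stop and return in any pattern: for every set $E$ of positive integers there is a complete sentence with $2^{\aleph_n}$ models of cardinality $\aleph_n$ for each $n\in E$, and with exactly one model of every other infinite cardinality. We also find, for every $n\ge1$, a complete sentence which is categorical in all infinite cardinals below $\aleph_n$ and whose largest models have cardinality $\aleph_n$. In particular, an $\aleph_1$-categorical sentence need not have a model of cardinality $\aleph_3$. The models code higher derived limits of inverse systems of free modules.

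## 1. Introduction

Let $\psi$ be a sentence of $L_{\omega_1\omega}$ in a countable vocabulary. We write $I(\lambda,\psi)$ for the number of isomorphism types of models of $\psi$ of cardinality $\lambda$. The *categoricity spectrum* of $\psi$ is the class
$$\{\lambda\ge\aleph_0 : I(\lambda,\psi)=1\}.$$
The sentence is *complete* if all its models satisfy the same sentences of $L_{\omega_1\omega}$. This is so whenever it has no finite models and $I(\aleph_0,\psi)=1$. We ask which sets of cardinals below $\aleph_\omega$ can be the trace of the spectrum of a complete sentence.

For a countable first-order theory the spectrum contains all uncountable cardinals or none [Mo]. For $L_{\omega_1\omega}$ the main positive result is Shelah's [Sh87]: if $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$, then a spectrum containing all the uncountable $\aleph_n$ contains every uncountable cardinal.

Hart and Shelah [HS] showed that finitely many of the $\aleph_n$ do not suffice. Baldwin and Kolesnikov [BK] computed the spectra of these examples, which are the intervals $[\aleph_0,\aleph_n]$. For abstract elementary classes with amalgamation and arbitrarily large models, Vasey [Va] proved, assuming that $\lambda\mapsto2^\lambda$ is injective, that the spectrum is empty, a finite interval, or an end segment. As far as we know, it has remained open whether a sentence of $L_{\omega_1\omega}$ can lose categoricity and then regain it.

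The existence of large models raises a second question. An $\aleph_1$-categorical sentence has a model of cardinality $\aleph_2$ [Sh88]. Must it have arbitrarily large models, or at least one of cardinality $2^{\aleph_0}$? Models of cardinality $2^{\aleph_0}$ exist in the pseudo-minimal case [BL], and a model of cardinality $(2^{\aleph_0})^+$ is the extra hypothesis under which [BLS] derives $\omega$-stability from $\aleph_1$-categoricity. Complete sentences whose models stop at $\aleph_n$ are given in [Hj] and [BKL], but we know of none that is $\aleph_1$-categorical.

Our method comes from the study of $L_{\infty\lambda}$-equivalent models. There Shelah [Sh228] reduced the counting of models to the computation of $\varprojlim^1$ of an inverse system. Shelah and Väisänen [SV] then computed this limit for systems of free modules whose generators carry an index lying above their level. They use the finiteness of supports twice. Together with uncountable cofinality, it bounds the supports occurring in a cocycle. And deleting some of the generators separates given cocycles from the coboundaries. We use both devices in higher degrees, over the directed set of finite subsets of a set $P$.

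The reduction takes the following form. The groups $H^d(P,D)$ are the derived limits of $D$, and *uniform* means that the system is defined from $P$ without any choices; see Section 2.

**Theorem 1.** *Let $D^j$ be uniform systems and $d_j\ge2$ integers, where $j$ ranges over a countable set $J$. There is a sentence $\psi$ without finite models such that, for every infinite set $P$, the number $I(|P|,\psi)$ equals the number of orbits of $\operatorname{Sym}(P)$ on $\prod_{j\in J}H^{d_j}(P,D^j)$.*

The coding is by torsors, as in [Sh228] and [HS]. What matters is the choice of a system in which each degree detects just one cardinal.

**Theorem 2.** *There is a uniform system $G$ such that the following holds for every $n\ge1$ and every infinite set $P$. If $|P|\ne\aleph_n$, then $H^{n+1}(P,G)=0$. If $|P|=\aleph_n$, then $\operatorname{Sym}(P)$ has $2^{\aleph_n}$ orbits on $H^{n+1}(P,G)$.*

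Together these give our main result.

**Theorem 3.** *For every set $E$ of positive integers there is a complete sentence $\psi_E$ such that, for all infinite $\lambda$,*
$$I(\lambda,\psi_E)=\begin{cases}2^{\lambda}&\text{if }\lambda=\aleph_n\text{ for some }n\in E,\\ 1&\text{otherwise.}\end{cases}$$

Thus a complete sentence can be categorical in every infinite cardinal except $\aleph_1$, and its spectrum can have infinitely many gaps. No single $\aleph_n$ can be left out of the hypothesis of Shelah's theorem, even if all larger cardinals are added to it. Also, Vasey's list of spectra does not survive the removal of amalgamation (compare the preprint [Es], where such a list is announced for all abstract elementary classes).

A twisted form of the coding answers the second question.

**Theorem 4.** *Suppose $n\in E\subseteq\{1,\dots,n\}$. There is a complete sentence $\varphi_E$ such that $I(\lambda,\varphi_E)=I(\lambda,\psi_E)$ for $\aleph_0\le\lambda\le\aleph_n$, and $I(\lambda,\varphi_E)=0$ for $\lambda>\aleph_n$.*

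So $\varphi_{\{2\}}$ is $\aleph_1$-categorical and has no model of cardinality $\aleph_3$. By [Sh88] this bound is optimal. If $2^{\aleph_0}>\aleph_2$, the sentence has no model of the cardinality of the continuum.

All our results are theorems of ZFC. The link between $\aleph_n$ and $\varprojlim^{n+1}$ is due to Goblot [Go] and Mitchell [Mi]. We quote the former's vanishing theorem, and prove the form of the latter's non-vanishing theorem that we need, using a variant of the $\Gamma$-invariant of [EM]. The concentration of cohomology in the single degree $n+1$ has a precedent in Holt's conjectures on locally finite groups; see [KT].

## 2. Preliminaries

All vector spaces are over the field $\mathbb F_2$. We identify the vector space with basis $B$ with the set of finite subsets of $B$, added by symmetric difference. For an infinite set $P$, we write $\operatorname{Fin}P$ for the set of its finite subsets.

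**Definition 2.1.** A *system over $P$* is a family $D=\langle D_s:s\in\operatorname{Fin}P\rangle$ of vector spaces such that $D_t$ is a subspace of $D_s$ whenever $s\subseteq t$. It is an inverse system whose maps are the inclusions.

For $\sigma=(s_0,\dots,s_i)\in(\operatorname{Fin}P)^{i+1}$, put $\bigcap\sigma=s_0\cap\dots\cap s_i$, and let $\sigma^j$ be $\sigma$ with its $j$-th entry removed. An *$i$-cochain* is a function $c$ on $(\operatorname{Fin}P)^{i+1}$ with $c(\sigma)\in D_{\bigcap\sigma}$ for all $\sigma$. The $i$-cochains form a space $C^i(P,D)$, and we set
$$\delta c(\tau)=\sum_j c(\tau^j).$$
The cohomology of this complex is $H^i(P,D)$. Note that $H^0(P,D)=\bigcap_sD_s$.

For infinite $Q\subseteq P$, the *restriction of $c$ to $Q$* is its restriction to tuples from $\operatorname{Fin}Q$. It is a cochain of the system $\langle D_s:s\in\operatorname{Fin}Q\rangle$.

*Remark.* Let $F^i_s$ be the vector space with basis $\{\sigma\in(\operatorname{Fin}P)^{i+1}:s\subseteq\bigcap\sigma\}$, and put $\partial\sigma=\sum_j\sigma^j$. For fixed $s$ this is the chain complex of the full simplex on $\{t:s\subseteq t\}$. Hence it is exact in positive degrees and has homology $\mathbb F_2$ in degree $0$.

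A morphism from $F^i$ into an inverse system $D$ amounts to a choice of one element of $D_{\bigcap\sigma}$ for each $\sigma$. So $F$ is a projective resolution of the constant system $\mathbb F_2$, cochains are morphisms $F^i\to D$, and $\delta c=c\circ\partial$. Therefore $H^i(P,D)=\varprojlim^iD$, and the following applies.

**Fact 2.2** (Goblot [Go]; see also [Je]). *If a directed set has cardinality at most $\aleph_m$, where $m<\omega$, then $\varprojlim^i$ vanishes on all inverse systems over it for $i\ge m+2$. In particular, $H^i(P,D)=0$ when $|P|\le\aleph_m$ and $i\ge m+2$.*

We also need a standard observation on products.

**Lemma 2.3.** *Suppose $P$ is the disjoint union of infinite sets $P'$ and $P''$, and $D$ is a system over $P$. For $u\in\operatorname{Fin}P''$ let $D^u=\langle D_{s\cup u}:s\in\operatorname{Fin}P'\rangle$. If $H^q(P',D^u)=0$ for all $u$ and all $q<m$, then $H^i(P,D)=0$ for $i<m$, and*
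$$H^m(P,D)\cong\varprojlim_{u}H^m(P',D^u).$$

*Proof.* We have $\operatorname{Fin}P=\operatorname{Fin}P'\times\operatorname{Fin}P''$. Let $F'$ and $F''$ be the above resolutions for $P'$ and $P''$. The complex whose value at $s\cup u$ is $F'_s\otimes F''_u$ is a projective resolution of the constant system over $P$. Its morphisms into $D$ form a first-quadrant double complex, with spectral sequence
$$E_2^{p,q}=\varprojlim\nolimits^p_uH^q(P',D^u)\ \Longrightarrow\ H^{p+q}(P,D).$$
By assumption the rows $q<m$ vanish, and the claim follows. ∎

**Definition 2.4.** We treat the elements of $P$ as atoms, and let $\operatorname{HF}(P)$ consist of these atoms and the hereditarily finite sets built from them. Every injection $g:P\to P'$ extends canonically to $\operatorname{HF}(P)$.

A *uniform system* $D$ assigns to every infinite set $P$ a system $D(P)$ over $P$. Its vectors must be finite subsets of $\operatorname{HF}(P)$, added by symmetric difference, and every injection $g:P\to P'$ must satisfy
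$$x\in D(P)_s\iff gx\in D(P')_{gs}.$$
We write $H^i(P,D)$ for $H^i(P,D(P))$. The group $\operatorname{Sym}(P)$ acts on cochains by $(gc)(\sigma)=g(c(g^{-1}\sigma))$, and hence on cohomology.

A *uniform cocycle* $w$ of $D$ assigns to every $P$ a cocycle $w_P$ of a fixed degree, so that $g(w_P(\sigma))=w_{P'}(g\sigma)$ for every injection $g:P\to P'$.

*Remark.* The structures $(\operatorname{HF}(P),\in,P)$ with $P$ infinite are, up to isomorphism, the models of one sentence of $L_{\omega_1\omega}$. In them, the relations $x\in D_s$, $x=w(\sigma)$ and $x+y=z$ depend only on the isomorphism type of the finite $\in$-structure generated by their arguments. There are countably many such types, and each is described by a first-order formula. So these relations are defined by formulas of $L_{\omega_1\omega}$ that do not depend on $P$.

## 3. The inverse system of free modules

In this section we prove Theorem 2, and then define the cocycle needed for Theorem 4.

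**Definition 3.1.** Let $P$ be an infinite set and $L$ a set, whose elements we call *labels*. The system $G(P,L)$ is defined by letting $G(P,L)_s$ be the vector space with basis
$$\{(t,l)\in\operatorname{Fin}P\times L:\ s\subseteq t\}.$$
Its cochains and cohomology are denoted by $C^i(P,L)$ and $H^i(P,L)$. The uniform system $G$ of Theorem 2 is given by $G(P)=G(P,P)$.

For $A\subseteq\operatorname{Fin}P\times L$, let $c\cap A$ be the cochain $\sigma\mapsto c(\sigma)\cap A$. The map $c\mapsto c\cap A$ is a linear projection commuting with $\delta$. In particular, for $L'\subseteq L$ the natural map $H^i(P,L')\to H^i(P,L)$ is a split injection.

**Lemma 3.2.** *Suppose $Q$ is a proper subset of $P$, $i\ge1$, and $c\in C^i(P,L)$ is a cocycle all of whose values are subsets of $\operatorname{Fin}Q\times L$. Then $c$ is a coboundary.*

*Proof.* Fix $a\in P\setminus Q$ and write $s^+=s\cup\{a\}$. Put
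$$b(s_0,\dots,s_{i-1})=\sum_{j<i}c(s_0,\dots,s_j,s_j^+,\dots,s_{i-1}^+).$$
Every entry on the right contains $s_0\cap\dots\cap s_{i-1}$, so $b\in C^{i-1}(P,L)$. Since $c$ is a cocycle, the usual prism identity gives
$$\delta b(s_0,\dots,s_i)=c(s_0,\dots,s_i)+c(s_0^+,\dots,s_i^+).$$
A pair $(t,l)$ in the last term would satisfy both $a\in t$ and $t\subseteq Q$. So that term is zero. ∎

The next lemma is the reason why categoricity returns.

**Lemma 3.3.** *If $m<\omega$ and $|P|\ge\aleph_m$, then $H^i(P,L)=0$ for all $i\le m$ and all $L$.*

*Proof.* We use induction on $m$. No finite set $t$ contains all finite subsets of $P$, so $H^0(P,L)=0$.

Let $m>0$. Split $P$ into $P'$ and $P''$ with $|P'|=\aleph_{m-1}$ and $|P''|\ge\aleph_m$. For $u\in\operatorname{Fin}P''$ put
$$L_u=\{v\in\operatorname{Fin}P'':u\subseteq v\}\times L.$$
The bijection $(t,l)\mapsto(t\cap P',(t\cap P'',l))$ identifies $G(P,L)^u$ with $G(P',L_u)$. By the induction hypothesis, $H^q(P',L_u)=0$ for $q<m$. The maps $H^m(P',L_u)\to H^m(P',L_\emptyset)$ are injective. So by Lemma 2.3 it suffices to show that a class $z$ lying in the images of all these maps is zero.

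Represent $z$ by a cocycle $c$. It has at most $\aleph_{m-1}$ values, each of them finite. Hence at most $\aleph_{m-1}$ labels $(v,l)$ occur in $c$, and some $a\in P''$ belongs to none of the corresponding sets $v$. The projection onto the labels in $L_{\{a\}}$ sends $c$ to zero. But it fixes $z$, because $z$ comes from $H^m(P',L_{\{a\}})$. Thus $z=0$. ∎

We turn to the degree in which the cohomology does not vanish.

**Lemma 3.4.** *If $P$ is countably infinite and $L\ne\emptyset$, then $H^1(P,L)\ne0$.*

*Proof.* Assume $P=\omega$, fix $l\in L$, and let $t_m=\{0,\dots,m\}$. For $s\in\operatorname{Fin}P$ the set
$$x(s)=\{(t_m,l):s\not\subseteq t_m\}$$
is finite. Put $c(s,s')=x(s)+x(s')$. If $(t_m,l)\in c(s,s')$, then $t_m$ contains one of $s$ and $s'$, and hence $s\cap s'$. So $c$ is a cochain, and it is clearly a cocycle.

Suppose $c=\delta b$. Then the finite set $y=x(s)+b(s)$ does not depend on $s$. For $s=\{m+1\}$, the pair $(t_m,l)$ belongs to $x(s)$ and not to $b(s)$. So $y$ contains $(t_m,l)$ for every $m$, a contradiction. ∎

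**Definition 3.5.** Suppose $n\ge1$ and $|P|=\aleph_n$. An infinite set $Q\subseteq P$ with $|Q|<\aleph_n$ is *closed* for a cochain $c$ of $G(P,P)$ if $c(\sigma)\subseteq\operatorname{Fin}Q\times Q$ for all tuples $\sigma$ from $\operatorname{Fin}Q$.

Let $c\in C^{n+1}(P,P)$ be a cocycle and let $Q$ be closed for $c$. Choose $Q'$ with $Q\subsetneq Q'\subseteq P$ and $|Q'|<\aleph_n$. By Fact 2.2, the restriction of $c$ to $Q'$ is $\delta b$ for some $n$-cochain $b$ on $Q'$ with values in $G(P,P)$. Restrict $b$ to $Q$ and intersect it with
$$A_Q=\operatorname{Fin}Q\times(P\setminus Q).$$
The result is a cochain $b_Q\in C^n(Q,P\setminus Q)$. It is a cocycle because $Q$ is closed for $c$. We denote its class by
$$o(c,Q)\in H^n(Q,P\setminus Q).$$

**Lemma 3.6.** *In the situation of Definition 3.5:*

*(a) The class $o(c,Q)$ does not depend on $Q'$ or $b$.*

*(b) If $Q$ is also closed for $e\in C^n(P,P)$, then $o(c+\delta e,Q)=o(c,Q)$.*

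*(c) If $g\in\operatorname{Sym}(P)$ and $gQ=Q$, then $o(gc,Q)=0$ if and only if $o(c,Q)=0$.*

*Proof.* (a) Let $b$ and $b'$ be two choices for the same $Q'$. Then $(b+b')\cap A_Q$ is a cocycle in $C^n(Q',P\setminus Q)$ with values in $\operatorname{Fin}Q\times(P\setminus Q)$. By Lemma 3.2 it is a coboundary. Restricting to $Q$ and intersecting with $A_Q$, we see that $b_Q+b'_Q$ is a coboundary too. Two different sets $Q'$ are compared by choosing $b$ on their union and restricting it to each.

(b) Use $b+e$ in place of $b$, and note that $e_Q=0$.

(c) Use $gQ'$ and $gb$ in place of $Q'$ and $b$. ∎

**Lemma 3.7.** *Suppose $n\ge1$, and $H^n(Q,L)\ne0$ whenever $|Q|=|L|=\aleph_{n-1}$. Let $P=\omega_n\times\omega_{n-1}$ and $P_\alpha=\alpha\times\omega_{n-1}$. Then for every $S\subseteq\omega_n$ there is a cocycle $c^S\in C^{n+1}(P,P)$ such that, for $0<\alpha<\omega_n$, the set $P_\alpha$ is closed for $c^S$ and*
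$$o(c^S,P_\alpha)\ne0\iff\alpha\in S.$$

*Proof.* We define cocycles $c_\alpha\in C^{n+1}(P_\alpha,P_\alpha)$ for $0<\alpha\le\omega_n$, each extending the earlier ones. Let $c_1=0$, and take unions at limit stages.

Suppose $c_\alpha$ is defined and $\alpha<\omega_n$. Since $|P_\alpha|=\aleph_{n-1}$, Fact 2.2 gives $b_\alpha\in C^n(P_\alpha,P_\alpha)$ with $\delta b_\alpha=c_\alpha$. Choose a cocycle
$$e_\alpha\in C^n(P_\alpha,P_{\alpha+1}\setminus P_\alpha)$$
which is not a coboundary if $\alpha\in S$, and is zero otherwise. This is possible by our assumption. Extend $b_\alpha+e_\alpha$ to a cochain $b\in C^n(P_{\alpha+1},P_{\alpha+1})$ by giving it the value zero on all new tuples, and put $c_{\alpha+1}=\delta b$. The restriction of $c_{\alpha+1}$ to $P_\alpha$ is $\delta b_\alpha+\delta e_\alpha=c_\alpha$, as required.

Let $c^S=c_{\omega_n}$. Each $P_\alpha$ is closed for $c^S$. By Lemma 3.6(a) we may compute $o(c^S,P_\alpha)$ from $Q'=P_{\alpha+1}$ and the cochain $b$ just used. The labels of $b_\alpha$ lie in $P_\alpha$ and those of $e_\alpha$ lie outside it, so $b_{P_\alpha}=e_\alpha$. Finally, the map
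$$H^n(P_\alpha,P_{\alpha+1}\setminus P_\alpha)\to H^n(P_\alpha,P\setminus P_\alpha)$$
is injective. So $o(c^S,P_\alpha)\ne0$ exactly when $\alpha\in S$. ∎

**Conclusion 3.8.** *If $n<\omega$ and $|P|=|L|=\aleph_n$, then $H^{n+1}(P,L)\ne0$. If $n\ge1$, then $\operatorname{Sym}(P)$ has exactly $2^{\aleph_n}$ orbits on $H^{n+1}(P,P)$.*

*Proof.* We use induction on $n$. The case $n=0$ is Lemma 3.4. For $n\ge1$ the first assertion follows from the second by renaming the labels. The induction hypothesis allows us to use Lemma 3.7, whose notation we adopt.

Suppose the classes of $c^S$ and $c^{S'}$ lie in the same orbit, say $c^{S'}=gc^S+\delta e$. The values of $e$ are finite, $|P_\alpha|<\aleph_n$, and $\aleph_n$ is regular and uncountable. Hence there is a closed unbounded set of $\alpha>0$ for which $gP_\alpha=P_\alpha$ and $P_\alpha$ is closed for $e$. For these $\alpha$, Lemmas 3.6 and 3.7 give
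$$\alpha\in S\iff\alpha\in S'.$$

Now split $\omega_n$ into $\aleph_n$ disjoint stationary sets. The unions of subfamilies are $2^{\aleph_n}$ sets $S$, no two of which agree on a closed unbounded set. So there are at least $2^{\aleph_n}$ orbits. There are no more, since there are only $2^{\aleph_n}$ cochains. ∎

**Proof of Theorem 2.** If $|P|<\aleph_n$, then $H^{n+1}(P,G)=0$ by Fact 2.2. If $|P|>\aleph_n$, the same holds by Lemma 3.3 with $m=n+1$. The case $|P|=\aleph_n$ is Conclusion 3.8. ∎

**Definition 3.9.** Let $n\ge1$, and let $F$ be the resolution from Section 2. Define a system $Z^n$ and a cochain $w^n\in C^{n+2}(P,Z^n)$ by
$$Z^n_s=\partial F^{n+2}_s=\{x\in F^{n+1}_s:\partial x=0\},\qquad w^n(\rho)=\partial\rho.$$
The second description of $Z^n_s$ shows that $Z^n$ is uniform. Since $\partial\partial=0$, the cochain $w^n$ is a uniform cocycle.

**Corollary 3.10.** *The cocycle $w^n$ is a coboundary if $|P|\le\aleph_n$, and is not a coboundary if $|P|=\aleph_{n+1}$.*

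*Proof.* The first claim is Fact 2.2. For the second, suppose $w^n=\delta c$. Then $c$ is a morphism $F^{n+1}\to Z^n$ with $c\circ\partial=\partial$.

Let $z:F^{n+2}\to G(P)$ be any cocycle. It vanishes on $\partial F^{n+3}$, which is the kernel of $\partial$. So $z=\bar z\circ\partial$ for a morphism $\bar z:Z^n\to G(P)$, and
$$z=\bar z\circ c\circ\partial=\delta(\bar z\circ c).$$
Thus $H^{n+2}(P,G)=0$, contrary to Conclusion 3.8. ∎

## 4. The models

We code the solutions of an equation $\delta c=w$. The case $w=0$ will give Theorem 1.

**Definition 4.1.** Let $D$ be a uniform system, $d\ge2$, and $w$ a uniform cocycle of $D$ of degree $d+1$. Put
$$X_{D,d,w}(P)=\{c\in C^d(P,D):\delta c=w\}\big/\delta C^{d-1}(P,D).$$
This set is empty if $w$ is not a coboundary, and is in bijection with $H^d(P,D)$ otherwise. The group $\operatorname{Sym}(P)$ acts on it, because it fixes $w$.

A *$(D,d,w)$-bundle over $P$* consists of the following.

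1. Pairwise disjoint nonempty sets $Y_\sigma$, for $\sigma\in(\operatorname{Fin}P)^d$, with a free and transitive action $(y,x)\mapsto y+x$ of $D_{\bigcap\sigma}$ on each $Y_\sigma$.

2. A function $f$ which, for every $\tau\in(\operatorname{Fin}P)^{d+1}$, maps $Y_{\tau^0}\times\dots\times Y_{\tau^d}$ into $D_{\bigcap\tau}$ and satisfies
$$f(y_0+x_0,\dots,y_d+x_d)=f(y_0,\dots,y_d)+x_0+\dots+x_d.$$

The last equation makes sense because $D_{\bigcap\tau^j}\subseteq D_{\bigcap\tau}$. A *section* is a choice $y$ of one point $y_\sigma$ in each $Y_\sigma$. It determines a $d$-cochain
$$c_y(\tau)=f(y_{\tau^0},\dots,y_{\tau^d}).$$
We require in addition:

3. $\delta c_y(\rho)=w(\rho)$ for every section $y$ and every $\rho\in(\operatorname{Fin}P)^{d+2}$.

For a given $\rho$, condition 3 mentions only a bounded finite number of the points $y_\sigma$. So it can be expressed by quantifying over $\rho$ and these points. By the remark after Definition 2.4, being a bundle over $P$ is therefore expressible in $L_{\omega_1\omega}$. For this we add to $\operatorname{HF}(P)$ a sort $Y=\bigcup_\sigma Y_\sigma$, and relations for the graphs of the projection of $Y$ to $(\operatorname{Fin}P)^d$, of the action, and of $f$.

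**Lemma 4.2.**

*(a) The class of $c_y$ in $X_{D,d,w}(P)$ depends only on the bundle. We call it the invariant of the bundle.*

*(b) Every element of $X_{D,d,w}(P)$ is the invariant of a bundle.*

*(c) A permutation $g$ of $P$ extends to an isomorphism between two bundles over $P$ if and only if it maps the invariant of the first to that of the second.*

*Proof.* (a) The sections are exactly the functions $y+b$ with $b\in C^{d-1}(P,D)$. By condition 2, $c_{y+b}=c_y+\delta b$.

(b) Given $c$ with $\delta c=w$, let $Y_\sigma=\{\sigma\}\times D_{\bigcap\sigma}$ with the action by translation, and put
$$f\big((\tau^0,x_0),\dots,(\tau^d,x_d)\big)=c(\tau)+x_0+\dots+x_d.$$
This is well defined, as $\tau^0$ and $\tau^d$ determine $\tau$. The zero section gives the cochain $c$. Every other section gives some $c+\delta b$, so condition 3 holds.

(c) An isomorphism extending $g$ carries a section $y$ to a section $y'$ with $c_{y'}=gc_y$.

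Conversely, suppose $g$ maps the first invariant to the second, and fix a section $y$ of the first bundle. By the computation in (a), the second bundle has a section $y'$ with $c_{y'}=gc_y$. The map
$$y_\sigma+x\ \longmapsto\ y'_{g\sigma}+gx$$
is a bijection which, together with $g$, preserves the projections and the actions. By condition 2 it also preserves $f$. ∎

**Conclusion 4.3.** *Let $(D^j,d_j,w_j)$, $j\in J$, be countably many triples as in Definition 4.1. There is a sentence $\psi$ without finite models such that, for every infinite set $P$, the number $I(|P|,\psi)$ equals the number of orbits of $\operatorname{Sym}(P)$ on*
$$\prod_{j\in J}X_{D^j,d_j,w_j}(P).$$

*Proof.* Let $\psi$ say that the universe is the disjoint union of $\operatorname{HF}(P)$, for an infinite set $P$ of atoms, and of sorts $Y^j$ for $j\in J$, and that each $Y^j$ carries a $(D^j,d_j,w_j)$-bundle over $P$.

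There are countably many sorts, each of cardinality $|P|$. So a model has the same cardinality as its set of atoms, and every model of cardinality $|P|$ has a copy whose set of atoms is $P$. An isomorphism between two such copies induces a permutation of $P$, which determines it on $\operatorname{HF}(P)$. The bundles for different $j$ are not linked by any relation. The claim now follows by applying Lemma 4.2 to each of them. ∎

**Proof of Theorem 1.** Take $w_j=0$ for all $j$ in Conclusion 4.3. ∎

**Proof of Theorem 3.** Apply Theorem 1 with $J=E$, using the system $G$ in degree $n+1$ for each $n\in E$. Then $I(|P|,\psi_E)$ is the number of orbits of $\operatorname{Sym}(P)$ on
$$\prod_{n\in E}H^{n+1}(P,G).$$
By Theorem 2 this product is trivial unless $|P|=\aleph_n$ for some $n\in E$. In that case only the $n$-th factor is nontrivial, and there are $2^{\aleph_n}$ orbits. Since $0\notin E$, there is exactly one countable model. So $\psi_E$ is complete. ∎

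**Proof of Theorem 4.** Apply Conclusion 4.3 to the triples $(G,m+1,0)$ for $m\in E$, together with the triple $(Z^n,n+1,w^n)$. Call the resulting sentence $\varphi_E$, and write $X(P)$ for the last factor of the product.

If $|P|<\aleph_n$, then $X(P)$ is nonempty by Corollary 3.10, and it is a single point by Fact 2.2. Hence $I(|P|,\varphi_E)=I(|P|,\psi_E)$. In particular $\varphi_E$ is complete.

If $|P|=\aleph_n$, then $X(P)$ is still nonempty. So the product maps equivariantly onto its factor $H^{n+1}(P,G)$, and has at least $2^{\aleph_n}$ orbits. This is the largest possible number of models of cardinality $\aleph_n$.

If $|P|=\aleph_{n+1}$, then $X(P)$ is empty by Corollary 3.10. So $\varphi_E$ has no model of cardinality $\aleph_{n+1}$. By the downward Löwenheim–Skolem theorem it has no larger model either. ∎
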